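\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\br}{\bar\rho}
\newcommand{\La}{\Lambda}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\Hm}{\dot H^{-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title[Stability of the Harris sheet]{Nonlinear stability of the Harris sheet and of field-reversed pinches for the 3D compressible viscous non-resistive MHD system}
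\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35B35, 35B40, 76W05}
\keywords{Non-resistive compressible MHD; Magnetic null surface; Global stability; Decay rates}

\begin{abstract}
The steady states of the $2\frac12$-D compressible MHD system are the vertical magnetic fields with constant total pressure. We prove that sheets and columns of this type are asymptotically stable for the full 3D viscous non-resistive equations in $\R^3$, under small localized displacements and velocities. The steady state may have any size, and its field may vanish and change sign, provided that the zeros are simple. The Harris current sheet and the field-reversed $\theta$-pinch are examples. No symmetry of the perturbation is assumed. When the field has a null surface, we also identify the optimal rates up to an arbitrarily small power of $t$: the derivatives of the density and the field along field lines decay like $t^{-7/8}$, while the third derivatives of the flow map grow like $t^{1/8}$.
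\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and the main results}

We study the stability of magnetic equilibria for the compressible viscous non-resistive magnetohydrodynamic (MHD) equations in $\R^3$,
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho v)=0,\\
&\rho(\p_tv+v\cdot\nabla v)-Lv+\nabla P(\rho)=(\nabla\times B)\times B,\\
&\p_tB-\nabla\times(v\times B)=0,\qquad \dv B=0.
\end{aligned}\right.
\end{equation}
Here $\rho$, $v$ and $B$ are the density, the velocity and the magnetic field. The pressure is $P(\rho)=A\rho^\gamma$ with $A>0$, $\gamma\ge1$, and
\[
L=\mu\Delta+(\lambda+\mu)\nabla\dv,\qquad \mu>0,\quad \lambda+2\mu>0.
\]

Neither $\rho$ nor $B$ is dissipated, and the small data theory relies on the tension of a background field. Most results concern a nonzero constant field. For incompressible fluids we refer to Lin, Xu and Zhang \cite{LXZ}, Xu and Zhang \cite{XZ}, Abidi and Zhang \cite{AZ}, and Pan, Zhou and Zhu \cite{PZZ}. For compressible fluids, the problem in $\R^2$ was solved by Wu and Wu \cite{WW}; see also Zhu \cite{Zhu}. In three dimensions, Tan and Wang \cite{TW} treated a slab, Wu and Zhai \cite{WZ} the torus with a Diophantine field, and Li, Li, Wu and Xu \cite{LLWX} the torus with a rational field and symmetric data. The Cauchy problem in $\R^3$ is described as open in \cite{DWZ} and again in \cite{GHPW}. Dong, Wu and Zhai \cite{DWZ} solved its $2\frac12$-D version, in which the flow is planar and the field is vertical. They found that the total pressure $P+\frac12|B|^2$ decays, although the density and the field need not.

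Less is known near nonconstant fields. Cai, Han and Zhao \cite{CHZ} and Cai and Song \cite{CS} proved nonlinear stability of 2D incompressible sheared fields, in domains that are periodic along the field. Both works require the field to be bounded away from zero. Fields that change sign have been studied in two dimensions for the linearized ideal equations \cite{ZZZ} and with positive resistivity \cite{ED}.

This paper treats the full 3D problem near large nonconstant equilibria whose field may vanish. We consider the steady states of the $2\frac12$-D system of \cite{DWZ},
\begin{equation}\label{eq}
\rho=\br(x_h),\qquad v=0,\qquad B=m(x_h)e_3,\qquad P(\br)+\tfrac12m^2=\Pi,
\end{equation}
where $x_h=(x_1,x_2)$ and $\Pi$ is a constant. We assume the following.
\begin{itemize}
\item[(H1)] $m$ is smooth and bounded together with its derivatives, and $\inf\br>0$.
\item[(H2)] $\nabla m\ne0$ wherever $m=0$.
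\item[(H3)] For $d=1$ (a sheet) or $d=2$ (a column), $m$ depends only on $(x_1,\dots,x_d)$, and $m^2-m_\infty^2\in L^1(\R^d)$ for some constant $m_\infty>0$.
\end{itemize}
These conditions imply that $m^2\to m_\infty^2$ at infinity in $\R^d$, and hence that
\begin{equation}\label{nondeg}
\inf\,(m^2+|\nabla m|^2)>0.
\end{equation}
No smallness is required. The basic example is the Harris sheet \cite{Harris} in a background plasma,
\[
m=m_\infty\tanh x_1,\qquad P(\br)=P_\infty+\tfrac12m_\infty^2\operatorname{sech}^2x_1,\qquad P_\infty>0.
\]
It is the standard model of a reconnecting layer, and resistivity makes such sheets unstable to tearing \cite{FKR}. The case $d=2$ contains $\theta$-pinches and field-reversed columns of arbitrary cross-section.

As in the classical energy principle \cite{BFKK}, we perturb \eqref{eq} by displacing the fluid, together with its field, and giving it a velocity. Let $X(t,y)=y+Y(t,y)$ be the position of the particle whose equilibrium position is $y$. Put $u=\p_tY$, $J=\det\nabla X$ and $\cC=\cof\nabla X$. The formulas
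\begin{equation}\label{frozen}
\rho\circ X=\frac{\br}{J},\qquad v\circ X=u,\qquad B\circ X=\frac{m\,\p_3X}{J}
\end{equation}
solve the first and third lines of \eqref{mhd}, and at $t=0$ they define the initial data. We write
\[
a=\rho\circ X-\br,\qquad b=B\circ X-me_3,\qquad
\varphi=\big(P(\rho)+\tfrac12|B|^2\big)\circ X-\Pi .
\]
Since $J\,B\cdot\nabla_x=m\p_3$, the momentum equation becomes
\begin{equation}\label{lag}
\br\,\p_tu=\dv(\mathbb S\cC-\varphi\cC)+m\p_3b,\qquad \p_tY=u,\qquad (Y,u)|_{t=0}=(Y_0,u_0),
\end{equation}
where $\mathbb S=\mu\nabla u(\nabla X)^{-1}+(\lambda+\mu)\operatorname{tr}\big(\nabla u(\nabla X)^{-1}\big)I$. We begin with the local theory.

\begin{proposition}[Local well-posedness]\label{local}
There is $\delta_*>0$ with the following property. If $Y_0\in H^3$, $u_0\in H^2$ and $\n{\nabla Y_0}_{L^\infty}\le\delta_*$, then \eqref{lag} has a unique solution with
\[
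Y\in C([0,T];H^3),\qquad u\in C([0,T];H^2)\cap L^2(0,T;H^3),\qquad \p_tu\in L^2(0,T;H^1).
\]
The time $T>0$ depends on the data only through an upper bound for $\n{Y_0}_{H^3}+\n{u_0}_{H^2}$.
\end{proposition}

Our main result follows. Throughout, $\n\cdot$ is the $L^2$ norm and $\jt=1+t$.

\begin{theorem}[Global stability]\label{main}
Assume \textup{(H1)--(H3)} and let $0<\delta<\frac18$. There are $\eps_*,C>0$ such that, if
\[
\eps_0:=\n{Y_0}_{H^3}+\n{u_0}_{H^2}+\n{(Y_0,u_0)}_{L^{6/5}}\le\eps_*,
\]
then the solution of \eqref{lag} is global, each $X(t)$ is a diffeomorphism of $\R^3$, and
\begin{gather}
\jt^{\frac12}\n{(a,u,b)}+\jt^{\frac78}\n{\p_3(a,u,b)}+\jt^{\frac38}\n{(a,u,b)}_{H^2}\le C\eps_0\jt^{\delta},\label{dec1}\\
\jt^{\frac3{16}}\n{Y}_{L^\infty}+\jt^{\frac18}\n{\nabla Y}_{L^\infty}+\jt^{-\frac18}\n{\nabla Y}_{H^2}\le C\eps_0\jt^{\delta}.\label{dec2}
\end{gather}
The corresponding solution of \eqref{mhd} satisfies
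\begin{equation}\label{dec3}
\n{(\rho-\br,\,v,\,B-me_3)(t)}_{L^\infty}\le C\eps_0\jt^{-\frac3{16}+\delta},\qquad
\int_0^\infty\n{\nabla v}_{L^\infty}\,dt\le C\eps_0 .
\end{equation}
\end{theorem}

\begin{remark}
The initial velocity is free, but the initial density and field must have the form \eqref{frozen}. We make no claim for other data. This form is necessary for the kind of convergence proved here. Indeed, suppose that a solution of \eqref{mhd} tends locally uniformly to \eqref{eq}, and that its flow map tends in $C^1_{\rm loc}$ to a diffeomorphism. Passing to the limit in the transport formulas for $\rho$ and $B$ gives \eqref{frozen} at $t=0$, with $X(0)$ the inverse of that diffeomorphism. Constant fields satisfy (H1)--(H3), but our concern is with large profiles and null surfaces.
\end{remark}

\subsection{Strategy of the proof of Theorem \ref{main}}
On the null surface $\Sigma=\{m=0\}$ there is no magnetic tension. Near $\Sigma$ the slow motion is modeled by $-\p_1^2\p_tY=y_1^2\p_3^2Y$, which suggests an unrelaxed layer of width $t^{-1/4}$. Each normal derivative should therefore cost a factor $t^{1/4}$, and the uniform Sobolev bounds available for nonvanishing fields must fail. Moreover, the coefficients are variable and there is no Poincar\'e inequality along the field.

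The proof has three main steps. First, an inequality adapted to the layer (Lemma \ref{layer}) and a duality argument give the decay of $\nabla\p_3Y$ from the resolvent of the linearized equation. Second, we control the kinetic energy of long waves by comparing this resolvent with the one at spatial infinity. The comparison needs no smallness of the profile. Third, these two bounds are inserted into weighted energy estimates whose top norm grows like $t^{1/8}$. Two cancellations in the pressure terms, and the divergence structure of the Jacobian, leave enough decay to close the argument.

Several tools are standard. The Lagrangian formulation follows \cite{LXZ,XZ,AZ,TW}, the use of the total pressure follows \cite{DWZ,LLWX}, and the cross terms in the energy go back to \cite{MN}. Coupling decaying low norms to a bounded or growing top norm is an idea used in \cite{GT,PZZ}.

Our second theorem shows that the layer does form, and that the exponents $\frac78$ and $\frac18$ cannot be improved.

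\begin{theorem}[Optimal rates]\label{sharp}
Assume \textup{(H1)--(H3)} and $\Sigma\ne\emptyset$, and let $n=\nabla m/|\nabla m|$ on $\Sigma$. Let $Y_*\in H^3\cap L^{6/5}$ and $u_*\in H^2\cap L^{6/5}$ satisfy
\begin{equation}\label{generic}
\int_\Sigma(\br u_*-LY_*)\cdot(n\times\nabla\p_3^2\psi)\,dS\ne0\qquad\text{for some }\psi\in C_c^\infty(\R^3).
\end{equation}
For each $\delta>0$ there are $c_0,t_0>0$ such that, for all sufficiently small $\eps>0$, the solution with data $\eps(Y_*,u_*)$ satisfies
\[
\n{\p_3(a,b)(t)}\ge c_0\eps\,t^{-\frac78-\delta},\qquad \n{\nabla Y(t)}_{H^2}\ge c_0\eps\,t^{\frac18-\delta}\qquad(t\ge t_0).
\]
\end{theorem}

Condition \eqref{generic} holds on an open dense set of data. It holds for suitable $u_*\in C_c^\infty$ with $Y_*=0$, in which case the density and the field are initially unperturbed.

Section \ref{s2} collects some inequalities. Proposition \ref{local}, Theorem \ref{main} and Theorem \ref{sharp} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}.

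We write $\ip{\cdot,\cdot}$ for the $L^2$ inner product. The constants in $\lesssim$ may depend on the equilibrium, on $A,\gamma,\mu,\lambda$ and on $\delta$, but never on time. We set
\[
D(w)=-\ip{Lw,w}\simeq\n{\nabla w}^2,\qquad
\n w_\sharp=\n w_{L^\infty_{y_3}L^2_{y_h}},\qquad
\n w_*=\n w^{\frac14}\n w_{H^1}^{\frac34}.
\]
No triangle inequality will be used for $\n\cdot_*$.

\section{Preliminaries}\label{s2}

\begin{lemma}\label{interp}
For $0<\delta\le\frac14$ and functions on $\R^3$,
\begin{gather}
\n w_\sharp^2\lesssim\n w\n{\p_3w},\qquad \n{\nabla w}_\sharp^2\lesssim\n{\p_3w}\n{\nabla^2w},\label{i1}\\
\n w_{L^\infty}\lesssim\n{\p_3w}^{\frac12-\delta}\n w_{H^2}^{\frac12+\delta},\qquad
\n w_{L^\infty}\lesssim\big(\n{\nabla w}\n{\nabla\p_3w}\big)^{\frac12-\delta}\n{\nabla w}_{H^2}^{2\delta},\label{i2}\\
\n{wh}\lesssim\n w_\sharp^{1-2\delta}\n w_{H^1}^{2\delta}\,\n h^\delta\n{\nabla h}^{1-\delta}.\label{prod}
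\end{gather}
\end{lemma}

\begin{proof}
For \eqref{i1}, integrate the $y_3$-derivative of the squared horizontal norm. For $\nabla_hw$, also integrate by parts in $y_h$. The bounds \eqref{i2} follow from H\"older's inequality in Fourier space, because
\[
|\xi_3|^{-1+2\delta}(1+|\xi|)^{-2-4\delta}\quad\text{and}\quad|\xi_3|^{-1+2\delta}|\xi|^{-2}(1+|\xi|)^{-8\delta}
\]
are integrable on $\R^3$. For \eqref{prod}, put $h$ in $L^2_{y_3}L^{2/\delta}_{y_h}$ by the planar Gagliardo--Nirenberg inequality. Put $w$ in $L^\infty_{y_3}L^{2/(1-\delta)}_{y_h}$ by interpolating between $\n w_\sharp$ and the trace embedding $H^1\subset L^\infty_{y_3}L^4_{y_h}$.
\end{proof}

We shall often take the Fourier transform in the variables $(y_{d+1},\dots,y_3)$, on which the equilibrium does not depend. The dual variable is $\xi'$, and $k=|\xi_3|>0$. On the \emph{fiber} with frequency $\xi'$, functions are defined on $\R^d$ and $\nabla$ means $(\p_1,\dots,\p_d,i\xi')$. The $H^1$ norm is formed with this gradient, and $\n\cdot_{\Hm}$ is the norm dual to $\n{\nabla\,\cdot}$. In particular $k\n w\le\n{\nabla w}$ and $k\n w_{\Hm}\le\n w$.

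\begin{lemma}\label{layer}
On $\R^3$, and uniformly on each fiber,
\begin{gather}
\n w^2\lesssim\n{mw}\n w_{H^1},\qquad \n w_{H^1}\lesssim\n{mw}+\n{\nabla w},\label{l1}\\
|\ip{h,\p_3w}|\lesssim\n h_*\,\n{m\p_3w}^{\frac34}\n{\nabla w}^{\frac14}.\label{l2}
\end{gather}
Moreover, on $\R^3$ and for $0<\delta\le\frac14$,
\begin{equation}\label{l3}
\n w_\sharp\lesssim\n{m\p_3w}^{\frac12-\delta}\n w_{H^1}^{\frac12+\delta}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove \eqref{l1} and \eqref{l2} on a fiber and then to use H\"older's inequality in $\xi'$. The first bound in \eqref{l1} follows from \eqref{nondeg} and
\[
\int|\nabla m|^2|w|^2=-\int m\,\dv(|w|^2\nabla m),
\]
and it implies the second. For $\ell>0$, \eqref{nondeg} also gives
\[
\frac{\ell}{m^2+\ell^2}\lesssim|m|+\nabla m\cdot\nabla\arctan\frac m\ell .
\]
Integrating by parts, we obtain $\int|h|^2(m^2+\ell^2)^{-1}\lesssim\ell^{-1}\n h\n h_{H^1}$. For $w\ne0$ choose $\ell^2=\n{mw}/\n w_{H^1}$. Then $\int(m^2+\ell^2)|w|^2\lesssim\n{mw}^2$ by \eqref{l1}, and the Cauchy--Schwarz inequality gives
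\[
|\ip{h,w}|\lesssim(\n h\n h_{H^1})^{\frac12}\big(\n{mw}^{\frac34}\n{\nabla w}^{\frac14}+\n{mw}\big).
\]
Multiply by $k$. Since $(1+k^{1/4})(\n h\n h_{H^1})^{1/2}\lesssim\n h_*$ and $k\n{mw}\lesssim\n{\nabla w}$, we get \eqref{l2}.

Finally, \eqref{l1} on the fibers gives $\n{|\p_3|^{1/2}w}^2\lesssim\n{m\p_3w}\n w_{H^1}$. Thus \eqref{l3} follows from
\[
\n w_\sharp\lesssim\n{|\p_3|^{\frac12-\delta}w}+\n{|\p_3|^{\frac12+\delta}w}\lesssim\n{|\p_3|^{\frac12}w}^{1-2\delta}\n w_{H^1}^{2\delta}.\qedhere
\]
\end{proof}

\section{The proof of Proposition \ref{local}}\label{s3}

The argument is the usual Lagrangian contraction. Equation \eqref{lag} has the form
\[
\br\,\p_tu-\dv(\mathbb A(\nabla Y)\nabla u)=\dv\mathbb B(y_h,\nabla Y),
\]
where $\mathbb A$ and $\mathbb B$ are smooth near $\nabla Y=0$, $\dv(\mathbb A(0)\nabla u)=Lu$ and $\mathbb B(y_h,0)=0$. If $\delta_*$ is small, the form $\ip{\mathbb A(\nabla Y_0)\nabla u,\nabla u}$ controls $\n{\nabla u}^2$. For $|\alpha|\le2$,
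\[
\n{[\p^\alpha,\mathbb A(\nabla Y_0)]\nabla u}\lesssim\n{\nabla Y_0}_{H^2}\n{\nabla u}_{H^{7/4}},
\]
which can be absorbed by interpolation. Hence the linear problem $\br\,\p_tu-\dv(\mathbb A(\nabla Y_0)\nabla u)=h$ has, for $T\le1$, a unique solution with
\[
\n u_{E_T}:=\n u_{L^\infty_TH^2}+\n u_{L^2_TH^3}+\n{\p_tu}_{L^2_TH^1}\le C(\n{Y_0}_{H^3})\big(\n{u_0}_{H^2}+\n h_{L^2_TH^1}\big).
\]
Given $\tilde u$ in a ball of $E_T$, put $\tilde Y=Y_0+\int_0^t\tilde u$ and solve this problem with
\[
h=\dv\big((\mathbb A(\nabla\tilde Y)-\mathbb A(\nabla Y_0))\nabla\tilde u+\mathbb B(y_h,\nabla\tilde Y)\big).
\]
Now $\n{\tilde Y-Y_0}_{H^3}\le T^{1/2}\n{\tilde u}_{E_T}$, and $H^2$ is an algebra. So both the size and the Lipschitz constant of $\tilde u\mapsto h\in L^2_TH^1$ are $O(T^{1/2})$ on the ball. For a sufficiently large ball and small $T$ we obtain a contraction. The same difference estimate gives uniqueness. \qed

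\section{The proof of Theorem \ref{main}}\label{s4}

\subsection{Reformulation and the energy functional}
Define
\begin{gather*}
c^2=\br P'(\br)+m^2,\qquad \La=\operatorname{diag}(1,\,1,\,1-m^2/c^2),\\
Z=m\p_3Y,\qquad q=mZ_3-c^2(J-1),\qquad V=(q,Z).
\end{gather*}
The matrix $\La$ is uniformly positive. Its only variable entry is independent of $y_3$, so $\La\nabla h=\dv(h\La)$ for scalar $h$. The map $V\mapsto(a,b)$ is a smooth diffeomorphism near $0$, which fixes $0$ and has coefficients depending only on $y_h$. Taylor's formula gives
\[
\varphi=q+O(|V|^2),\qquad b=Z-m(J-1)e_3+O(|V|^2).
\]
Substituting $J-1=(mZ_3-q)/c^2$ and using the Piola identity $\dv\cC=0$, we rewrite \eqref{lag} as
\begin{equation}\label{sys}
\br\,\p_tu-Lu+\Phi=f,\qquad \Phi:=\La(\nabla q-m^2\p_3^2Y),\qquad q=-c^2\big(\dv(\La Y)+N\big).
\end{equation}
Here $N=J-1-\dv Y$ and
\begin{equation}\label{deff}
f=\dv\sigma-(\cC-I)\nabla q=\dv\big(\sigma-q(\cC-I)\big).
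\end{equation}
The tensor $\sigma$ is the sum of $(\mathbb A(\nabla Y)-\mathbb A(0))\nabla u$ and of a quadratic form in $V$ whose coefficients are smooth functions of $(y_h,\nabla Y)$. The Piola identity also gives
\begin{equation}\label{piola}
\begin{aligned}
\p_tN&=(\cC-I):\nabla u=\dv g,& g&:=(\cC-I)^{\mathsf T}u,\\
\p_3N&=(\cC-I):\nabla\p_3Y=\dv G,& G&:=(\cC-I)^{\mathsf T}\p_3Y.
\end{aligned}
\end{equation}

Fix a solution on $[0,T]$ and a small $\delta>0$. For a function $h(t)$ put
\[
|h|_{p,r}=\n{\jt^rh}_{L^p((0,T),\,dt/\jt)},\qquad
\{h\}_r=|h|_{2,r-\delta},\qquad [h]_r=|h|_{\infty,r-\delta}+\{h\}_r .
\]
Our functional is $\cX=\cX(T)=\cX_0+\cX_1+\cX_2$, where
\begin{align*}
\cX_0&=\big[\n{\nabla Y}\big]_0+\big[\n{(u,V)}\big]_{\frac12}+\big\{\n{\nabla u}\big\}_1,\\
\cX_1&=\big[\n{\nabla\p_3Y}\big]_{\frac38}+\big[\n{\p_3(u,V)}\big]_{\frac78}+\big\{\n{\nabla\p_3u}\big\}_{\frac{11}8},\\
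\cX_2&=\big[\n{\nabla Y}_{H^2}\big]_{-\frac18}+\big[\n{(u,V)}_{H^2}\big]_{\frac38}+\{\cD\}_{\frac78},
\qquad \cD:=\n{\nabla u}_{H^2}+\n{(\nabla q,\Phi)}_{H^1}.
\end{align*}
We assume that $\cX$ is small, and we shall prove
\begin{equation}\label{goal}
\cX\lesssim K,\qquad K:=\eps_0+\cX^{3/2}.
\end{equation}

\subsection{Nonlinear estimates}
We write $h=O_p(r)$ if
\[
|h|_{p,\,r-C_1\delta}\lesssim\cX^j
\]
for a numerical constant $C_1$, where $j=1,2,3$ according as $h$ is linear, quadratic or cubic to leading order. Under multiplication, the values of $r$ add, and so do those of $1/p$. Also $O_\infty(r)$ implies $O_2(r)$, which implies $O_1(r)$. The notation is used finitely many times, and we take $\delta$ so small that $C_1\delta<\frac1{256}$ in every instance.

Lemma \ref{interp}, together with \eqref{l1} and \eqref{l3} for $w=\p_3Y$, gives
\begin{equation}\label{rates}
\begin{aligned}
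\n{\nabla Y}_{L^\infty}+\n{\nabla^2Y}_\sharp&=O_\infty(\tfrac18),&\qquad \n{\nabla Y}_\sharp+\n Y_{L^\infty}&=O_\infty(\tfrac3{16}),\\
\n{\nabla u}_{L^\infty}+\n{\nabla^2u}_\sharp&=O_2(\tfrac98),& \n{\nabla u}_\sharp&=O_2(\tfrac{19}{16}),\\
\n V_{L^\infty}+\n{\p_3Y}_\sharp&=O_\infty(\tfrac58),& \n{\p_3Y}_{H^1}&=O_\infty(\tfrac38).
\end{aligned}
\end{equation}
In particular $\nabla Y$ is uniformly small, so the usual tame product and composition estimates apply. From \eqref{prod} we obtain
\begin{equation}\label{products}
\begin{aligned}
\n{\nabla Y\,q}&=O_2(\tfrac{17}{16}),& \n{\nabla Y\,u}+\n{\nabla^2Y\,u}&=O_2(\tfrac98),\\
\n{\nabla^2Y\,\nabla q}&=O_2(1),& \n{\nabla^2Y\,\p_3Y}&=O_2(\tfrac12),\\
\n{\p_3Y\,\nabla q}&=O_2(\tfrac32),& \n{\p_3Y}_{L^4}^2&=O_2(1),\\
\n{\nabla u\,\nabla q}&=O_1(\tfrac{33}{16}),& \n{\nabla^2u\,\nabla q}&=O_1(2).
\end{aligned}
\end{equation}
In each product the first factor plays the role of $w$ in \eqref{prod}.

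\begin{lemma}\label{nonlin}
We have
\begin{gather}
\n\sigma+\n g_{H^1}=O_2(\tfrac98),\qquad \n{\p_3\sigma}=O_2(\tfrac32),\qquad \n G_{H^1}=O_2(\tfrac12),\label{n1}\\
\n f_{H^1}+\n{\p_tN}_{H^2}+\jt^{-1}\n N_{H^2}+\n{m\p_3G}+\n{m^2\p_3^2N}=O_2(1),\label{n2}\\
\n f_{\Hm}=O_2(\tfrac{17}{16}),\qquad \n f_*=O_2(1+\tfrac1{128}).\label{n3}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{n1} follow from \eqref{rates}, \eqref{products} and
\begin{gather*}
|\sigma|\lesssim|\nabla Y||\nabla u|+|V|^2,\\
|\p_3\sigma|\lesssim|\nabla\p_3Y|(|\nabla u|+|V|^2)+|\nabla Y||\nabla\p_3u|+|V||\p_3V|.
\end{gather*}
Next, $\n N_{H^2}\lesssim\n{\nabla Y}_{L^\infty}\n{\nabla Y}_{H^2}=O_2(0)$ and
\begin{align*}
\n\sigma_{H^2}+\n{\p_tN}_{H^2}&\lesssim\n{\nabla Y}_{L^\infty}\n{\nabla u}_{H^2}+\n V_{L^\infty}\n V_{H^2}\\
&\quad+\n{\nabla Y}_{H^2}\big(\n{\nabla u}_{L^\infty}+\n V_{L^\infty}^2\big)=O_2(1),\\
\n{(\cC-I)\nabla q}_{H^1}&\lesssim\n{\nabla Y}_{L^\infty}\n{\nabla q}_{H^1}+\n{\nabla^2Y\,\nabla q}=O_2(1).
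\end{align*}
Both terms in $m\p_3G=(\p_3\cC)^{\mathsf T}Z+(\cC-I)^{\mathsf T}\p_3Z$ are $O_2(1)$ in $L^2$. Differentiating \eqref{piola} gives
\begin{equation}\label{N33}
\p_3^2N=(\cC-I):\nabla\p_3^2Y+\p_3\cC:\nabla\p_3Y .
\end{equation}
Since $m^2\p_3^2Y=\nabla q-\La^{-1}\Phi$, we have $\n{m^2\nabla\p_3^2Y}\lesssim\cD+\n{\p_3Z}=O_2(\frac78)$. Also
\[
\n{m\nabla\p_3Y}_{L^4}^2\lesssim\n{\nabla Z}_{L^4}^2+\n{\p_3Y}_{L^4}^2\lesssim\n Z_{L^\infty}\n{\nabla^2Z}+\n{\p_3Y}_{L^4}^2=O_2(1).
\]
This proves \eqref{n2}. The first bound in \eqref{n3} follows from the divergence form in \eqref{deff}. The second follows from $\n f_*\lesssim\n f_{\Hm}^{1/8}\n f_{H^1}^{7/8}$.
\end{proof}

In particular,
\begin{equation}\label{NN}
\cN:=\eps_0+\int_0^T\big(\n f_{\Hm}+\n f_*+\n g_{H^1}\big)\,dt\lesssim\eps_0+\cX^2.
\end{equation}

\subsection{Resolvent estimates}
Let $\cK w=-\La\nabla(c^2\dv(\La w))-m^2\La\p_3^2w$. This operator is symmetric, and
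\[
\n{m\p_3w}^2\lesssim\ip{\cK w,w}=\n{c\dv(\La w)}^2+\n{m\La^{1/2}\p_3w}^2\lesssim D(w).
\]
System \eqref{sys} reads
\begin{equation}\label{second}
\br\,\p_t^2Y-L\p_tY+\cK Y=f+\La\nabla(c^2N).
\end{equation}
For $\operatorname{Re}z>0$ put $\cP(z)=z^2\br-zL+\cK$. Then $\operatorname{Re}\big(\bar z\ip{\cP(z)w,w}\big)\ge|z|^2D(w)$. By the Lax--Milgram lemma, $\cP(z)$ is invertible from $H^1$ to $H^{-1}$ on each fiber. Its adjoint is $\cP(\bar z)$.

\begin{lemma}\label{res}
The following estimates are uniform in the fiber and in $\operatorname{Re}z>0$.

\textup{(i)} If $\cP(z)w=h$, then
\begin{equation}\label{r1}
|z|\n{\nabla w}\lesssim\n h_{\Hm},\qquad k\n{\nabla w}\lesssim|z|^{-\frac58}\big(\n h_*+\n h_{\Hm}\big).
\end{equation}
If $|z|\ge1$, then also $|z|^2\n w\lesssim\n h$.

\textup{(ii)} If $\cP(z)w=\La\nabla(c^2\dv H)$, then
\begin{equation}\label{r2}
\begin{aligned}
\n{\nabla w}&\lesssim\n H_{H^1}+k|z|^{-\frac12}\n{mH}&&\text{if }|z|\le1,\\
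\n w_{H^1}&\lesssim|z|^{-1}\n H_{H^1}&&\text{if }|z|\ge1.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
If $\cP(z)w=h$, then
\begin{equation}\label{pair}
z^2\n{\sqrt{\br}\,w}^2+zD(w)+\ip{\cK w,w}=\ip{h,w}.
\end{equation}
Multiplying by $\bar z$ and taking real parts gives $|z|D(w)\le|\ip{h,w}|$. This proves the first bound in \eqref{r1}. Using \eqref{pair} again,
\begin{equation}\label{pair2}
|\ip{h,w}|\lesssim|z|^{-1}\n h_{\Hm}^2,\qquad |z|^2\n w^2\lesssim(1+|z|^{-1})|\ip{h,w}|.
\end{equation}
Since $k\n h_{\Hm}\le\n h\le\n h_*$ and $\n{\La\nabla(c^2\dv H)}_{\Hm}\lesssim\n H_{H^1}$, all the assertions for $|z|\ge1$ follow.

For $|z|\le1$ we argue by duality. Let $\n\phi_{\Hm}=1$ and $\cP(\bar z)\zeta=\phi$. By the above,
\begin{equation}\label{dual1}
|z|\n{\nabla\zeta}+|z|^2\n\zeta\lesssim1 .
\end{equation}
We claim that, for a sufficiently large constant $C_0$,
\begin{equation}\label{dual2}
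k\n{m\zeta}\lesssim|z|^{-\frac12}\qquad\text{if }k\ge C_0|z|.
\end{equation}
Indeed, \eqref{pair} and \eqref{l1} give
\[
k^2\n{m\zeta}^2\lesssim|\ip{\phi,\zeta}|+|z|^2\n\zeta^2\lesssim|z|^{-1}+|z|^2\n{\nabla\zeta}^2+|z|^2\n{m\zeta}^2,
\]
and the last term can be absorbed.

In case (i), $\ip{w,\phi}=\ip{h,\zeta}$. If $k\le C_0|z|$, then $k|\ip{h,\zeta}|\lesssim\n h_{\Hm}$ by \eqref{dual1}. Otherwise \eqref{l2}, \eqref{dual1} and \eqref{dual2} give
\[
k|\ip{h,\zeta}|\lesssim\n h_*\,|z|^{-\frac38}|z|^{-\frac14}.
\]
This proves \eqref{r1}.

In case (ii), put $q_\zeta=-c^2\dv(\La\zeta)$. Two integrations by parts and the equation for $\zeta$ give
\[
\ip{w,\phi}=-\ip{H,\nabla q_\zeta}=-\ip{\La^{-1}H,\ \phi-\bar z^2\br\zeta+\bar zL\zeta}+k^2\ip{mH,m\zeta}.
\]
The first term is $O(\n H_{H^1})$ by \eqref{dual1}. Finally $k^2\n{m\zeta}\lesssim1+k|z|^{-1/2}$, by \eqref{dual1} when $k\le C_0|z|$ and by \eqref{dual2} otherwise.
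\end{proof}

\subsection{Estimates for the layer and for low frequencies}

\begin{lemma}\label{linear}
For $0\le t\le T$,
\begin{equation}\label{lin}
\int_0^t\n{\nabla\p_3Y}^2\,ds\lesssim K^2\jt^{\frac14},\qquad
\int_0^t\n u^2\,ds\lesssim K^2\log(2+t).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. The Laplace transform.}
Fix $t$, and put $\kappa=\jt^{-1}$ and $z=\kappa+i\tau$. Extend $f,g,G$ by zero after time $t$, and denote their Laplace transforms by $\tilde f,\tilde g,\tilde G$. Extend $N$ by $N(t)$. We continue $Y$ as the solution of the linear equation \eqref{second}. Separately, we continue $\p_3Y$ as the solution of the same equation with right side $\p_3f+\La\nabla(c^2\dv G)$. These linear problems have unique finite energy solutions, of at most polynomial growth, and nothing changes on $[0,t]$.

We have $N(0)=\dv g_0$, where
\[
g_0=\int_0^1(\cof(I+s\nabla Y_0)-I)^{\mathsf T}Y_0\,ds,\qquad \n{g_0}_{H^1}\lesssim\eps_0.
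\]
Let $w$ and $\eta$ be the Laplace transforms of $\p_s(Y-e^{-s}Y_0)$ and $\p_3Y-e^{-s}\p_3Y_0$. They satisfy
\begin{equation}\label{lap}
\cP(z)w=zh+\La\nabla(c^2\dv H),\qquad \cP(z)\eta=\p_3h+\La\nabla(c^2\dv\tilde G),
\end{equation}
with
\[
h=\tilde f+\br(u_0+Y_0)-(1+z)^{-1}(\br+L+\cK)Y_0,\qquad H=\tilde g+g_0 .
\]
The data terms in $h$ are $O(\eps_0)$ in $H^1\cap\Hm$, because $L^{6/5}(\R^3)\subset\Hm$. By Plancherel's theorem it suffices to estimate $\int\n{\nabla\eta}^2d\tau$ and $\int\n w^2d\tau$.

\textbf{Step 2. The first estimate.}
Apply \eqref{r1} to each $f(s)$ and to each data term, and apply \eqref{r2} to $\tilde G$. Note that
\[
\int|z|^{-\frac54}\,d\tau\lesssim\jt^{\frac14},\qquad \int_{|z|\le1}|z|^{-1}\,d\tau\lesssim\log(2+t).
\]
Minkowski's inequality in $s$ and integration over the fibers yield
\[
\Big(\int\n{\nabla\eta}^2d\tau\Big)^{\frac12}\lesssim\jt^{\frac18}\cN+\n G_{L^2(0,t;H^1)}+\log^{\frac12}(2+t)\,\n{m\p_3G}_{L^1(0,t;L^2)} .
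\]
By Lemma \ref{nonlin} and \eqref{NN}, the right side is $O(K\jt^{1/8})$.

\textbf{Step 3. Reduction of the second estimate.}
By Minkowski's inequality there are functions $M(\xi')$ and $M_1(\xi)$, independent of $\tau$, such that
\[
\n h_{\Hm}+\n h+\n H_{H^1}\le M(\xi')\ \text{ on each fiber},\qquad
|\xi|^{-1}|\hat h(\xi)|+|\hat H(\xi)|\le M_1(\xi),
\]
and $\n M_{L^2}+\n{M_1}_{L^2}\lesssim\cN$. Here the hat is the Fourier transform in all three variables.

We work on a fiber. If $|z|\ge1$, Lemma \ref{res} gives $\n w\lesssim M/|z|$. If $|z|\le1$, it gives
\[
\n{\nabla w}\lesssim(1+k|z|^{-\frac12})M.
\]
In particular $\n w\le k^{-1}\n{\nabla w}\lesssim|z|^{-1/2}M$ when $|z|\le\min(1,k^2)$. These two ranges contribute $O(M^2\log(2+t))$ to $\int\n w^2d\tau$.

There remains the set $\Gamma=\{\tau:k^2\le|z|\le1\}$, on which $\n{\nabla w}\lesssim M$. The frequencies $|\xi|\ge1$ contribute $O(M^2)$ there, so we need only consider $|\xi|\le1$. Pairing the equation for $w$ with $w$ shows that $|z|^2\n w^2\lesssim M^2$ on $\Gamma$. Thus, with $p=-z^{-1}c^2(\dv(\La w)+\dv H)$,
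\begin{equation}\label{onG}
(|z|+k)\n w+\n{\nabla w}+\n{zp}\lesssim M,
\end{equation}
and the first equation in \eqref{lap} becomes
\begin{equation}\label{wp}
z\br w-Lw+\La\nabla p+z^{-1}k^2m^2\La w=h .
\end{equation}

\textbf{Step 4. Comparison with the system at infinity.}
Let $\rho_\infty,c_\infty,\La_\infty$ be the limits of $\br,c,\La$ at infinity in $\R^d$. Each coefficient differs from its limit by $O(\chi)$, where $\chi=|m^2-m_\infty^2|\in L^1\cap L^\infty(\R^d)$. Put
\[
\Theta=z^{-1}m^2\La\p_3w+p(\La_\infty-\La)e_3.
\]
Then \eqref{wp} and the definitions of $p$ and $\Theta$ give
\begin{equation}\label{const}
\left\{\begin{aligned}
z\rho_\infty w-Lw+\La_\infty\nabla p-\p_3\Theta&=h+s_1,\\
c_\infty^{-2}zp+\dv(\La_\infty w)&=-\dv H+s_2,\\
z\Theta-m_\infty^2\La_\infty\p_3w&=s_3,
\end{aligned}\right.
\end{equation}
where
\begin{gather*}
s_1=(\rho_\infty-\br)zw,\qquad s_2=(c_\infty^{-2}-c^{-2})zp+(\La_\infty-\La)_{33}\p_3w_3,\\
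s_3=(m^2\La-m_\infty^2\La_\infty)\p_3w+zp(\La_\infty-\La)e_3 .
\end{gather*}
Hence $\mathbf s=(s_1,s_2,s_3)$ satisfies $|\mathbf s|\lesssim\chi\big((|z|+k)|w|+|zp|\big)$. We claim that
\begin{equation}\label{sL1}
\n{\mathbf s}_{L^1(\R^d)}\lesssim(|z|+k)^{1-\frac d2}M\qquad(\tau\in\Gamma,\ |\xi'|\le1).
\end{equation}
For $d=2$ this follows from \eqref{onG} and $\chi\in L^2$. For $d=1$, Agmon's inequality gives $(|z|+k)\n w_{L^\infty}\lesssim(|z|+k)^{1/2}M$. The first component of \eqref{wp}, multiplied by $z$, gives
\[
\n{\p_1(zp)}_{H^{-1}(\R)}\lesssim(|z|+k)M .
\]
So the part of $zp$ with $|\xi_1|\ge1$ is $O((|z|+k)M)$ in $L^2$. By \eqref{onG} and Agmon's inequality, the part with $|\xi_1|\le1$ is $O((|z|+k)^{1/2}M)$ in $L^\infty$. This proves \eqref{sL1}.

After a Fourier transform, \eqref{const} is the resolvent equation of a system $\p_sU=\mathcal A(\xi)U$ for $U=(w,p,\Theta)\in\mathbb C^7$. Along this system,
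\[
\frac d{ds}\big(\rho_\infty|w|^2+c_\infty^{-2}|p|^2+m_\infty^{-2}|\La_\infty^{-1/2}\Theta|^2\big)\le-2\min(\mu,\lambda+2\mu)|\xi|^2|w|^2 .
\]
Let $S(z,\xi)$ consist of the three rows of $(z-\mathcal A(\xi))^{-1}$ that give $w$, and put $\omega=|\xi|+\sqrt\kappa$. The energy inequality and Plancherel's theorem give
\begin{equation}\label{S1}
\int_\R|S(z,\xi)|^2\,d\tau\lesssim\min(|\xi|^{-2},\kappa^{-1})\lesssim\omega^{-2}.
\end{equation}
For $|\xi|\le1$ we have $|\mathcal A(\xi)|\lesssim|\xi|$, so $|S|\lesssim|z|^{-1}$ when $|z|\ge C\omega$ with $C$ large. Splitting the integral at $|z|=C\omega$, we find
\begin{equation}\label{S2}
\int_\Gamma(|z|+k)^{2-d}|S(z,\xi)|^2\,d\tau\lesssim\omega^{-d}.
\end{equation}
By \eqref{const}--\eqref{S2},
\[
\int_\Gamma|\hat w(z,\xi)|^2\,d\tau\lesssim M_1(\xi)^2+\omega^{-d}M(\xi')^2\qquad(|\xi|\le1).
\]
The integral of $\omega^{-d}$ over $(\xi_1,\dots,\xi_d)$ in the unit ball is $O(\log(2+t))$. Integration in $\xi$ and \eqref{NN} complete the proof.
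\end{proof}

Summing \eqref{lin} over dyadic time intervals, and integrating $\p_tY=u$, we get
\begin{equation}\label{input}
\big\{\n{\nabla\p_3Y}\big\}_{\frac38}+\big\{\n u\big\}_{\frac12}+\big[\n Y\big]_{-\frac12}\lesssim K .
\end{equation}

\subsection{Lower-order energy estimates}
For $j=0,1$ put
\begin{align*}
E_j&=\n{\sqrt{\br}\,\p_3^ju}^2+\n{c^{-1}\p_3^jq}^2+\n{\La^{1/2}\p_3^jZ}^2\simeq\n{\p_3^j(u,V)}^2,\\
I_j&=\ip{\br\,\p_3^ju,\p_3^jY}+\tfrac12D(\p_3^jY).
\end{align*}

\begin{lemma}\label{low}
We have $\cX_0+\cX_1\lesssim K$.
\end{lemma}

\begin{proof}
Pair \eqref{sys} with $Y$ and with $u$. In the second pairing, the term $-\ip{(\cC-I)\nabla q,u}=\ip{q,\p_tN}$ cancels the contribution of $N$. By \eqref{products} and Lemma \ref{nonlin},
\begin{align*}
I_0'+E_0&=2\n{\sqrt{\br}\,u}^2+\ip{f,Y}-\ip{q,N}=2\n{\sqrt{\br}\,u}^2+O_1(\tfrac{17}{16}),\\
\tfrac12E_0'+D(u)&=-\ip{\sigma,\nabla u}=O_1(\tfrac{17}8).
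\end{align*}
Integrate the first identity with weight $\jt^{-2\delta}$. The derivative of the weight has the favorable sign on $D(Y)$, and by \eqref{input} the cross term in $I_0$ contributes $O(K\cX_0)$. Therefore
\[
\big[\n{\nabla Y}\big]_0^2+\{E_0^{1/2}\}_{\frac12}^2\lesssim K^2+K\cX_0 .
\]
Now integrate the second identity with weight $\jt^{1-2\delta}$. The derivative of the weight produces $\{E_0^{1/2}\}_{1/2}^2$, which has just been bounded. Thus $\cX_0^2\lesssim K^2+K\cX_0$, and $\cX_0\lesssim K$.

Next apply $\p_3$ to \eqref{sys}, and pair with $\p_3Y$ and with $\p_3u$:
\begin{equation}\label{e1}
I_1'+E_1=2\n{\sqrt{\br}\,\p_3u}^2+F_1,\qquad \tfrac12E_1'+D(\p_3u)=F_2,
\end{equation}
where
\[
F_1=\ip{\p_3f,\p_3Y}+\ip{q,\p_3^2N},\qquad F_2=\ip{\p_3f,\p_3u}-\ip{\p_3q,\p_3\p_tN}.
\]
By \eqref{deff}, \eqref{piola} and \eqref{N33}, the terms containing the undifferentiated factor $\cC-I$ cancel in both expressions. What is left is
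\begin{align*}
F_1&=-\ip{\p_3\sigma,\nabla\p_3Y}-\ip{(\p_3\cC)\nabla q,\p_3Y},\\
F_2&=-\ip{\p_3\sigma,\nabla\p_3u}+2\ip{q,\p_3\cC:\nabla\p_3u}+\ip{q,\p_3^2\cC:\nabla u}.
\end{align*}
Thus $|F_1|\lesssim(\n{\p_3\sigma}+\n{\p_3Y\,\nabla q})\n{\nabla\p_3Y}=O_1(\frac{15}8)$.

For $F_2$, let $\cT$ be the symmetric trilinear form with $\cT(X,X,X)=\det\nabla X$. Then
\[
\p_3\cC:\nabla\p_3u=6\cT(\p_3Y,X,\p_3u),\qquad
\p_3^2\cC:\nabla u=6\cT(\p_3Y,\p_3Y,u)+6\cT(\p_3^2Y,X,u).
\]
Moreover $\cT(w_1,w_2,w_3)=\dv(\mathcal M(\nabla w_2,\nabla w_3)w_1)$ for a bilinear matrix $\mathcal M$. We move this divergence onto $q$ and put $Q=\mathcal M(\nabla X,\nabla u)^{\mathsf T}\nabla q$. This gives
\begin{align*}
|F_2|&\lesssim(\n{\p_3\sigma}+\n{\p_3Y\,\nabla q})\n{\nabla\p_3u}\\
&\quad+\n{\p_3Y\,\nabla q}\n{\nabla\p_3Y}\n{\nabla u}_{L^\infty}+|\ip{Q,\p_3^2Y}|.
\end{align*}
The first two terms are $O_1(\frac{23}8)$. By \eqref{products}, $\n Q=O_1(\frac{33}{16})$ and
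\[
\n Q_{H^1}\lesssim\n{\nabla u}_{L^\infty}\big(\n{\nabla q}_{H^1}+\n{\nabla^2Y\,\nabla q}\big)+\n{\nabla^2u\,\nabla q}=O_1(2).
\]
So $\n Q_*=O_1(2+\frac1{64})$, and \eqref{l2} with $w=\p_3Y$ gives
\[
|\ip{Q,\p_3^2Y}|\lesssim\n Q_*\n{\p_3Z}^{\frac34}\n{\nabla\p_3Y}^{\frac14}=O_1(\tfrac{11}4+\tfrac1{64}).
\]
Consequently $\int_0^T(\jt^{3/4}|F_1|+\jt^{7/4}|F_2|)\,dt\lesssim\cX^3$.

Integrate the first identity in \eqref{e1} with weight $\jt^{3/4-2\delta}$. The derivative of the weight acting on $D(\p_3Y)$ is controlled by \eqref{input}, and the term $\n{\sqrt{\br}\,\p_3u}^2$ is controlled by $\cX_0^2$. The cross term satisfies $|\ip{\br\,\p_3u,\p_3Y}|\lesssim\n u\n{\nabla\p_3Y}$, so it contributes $O(K\cX_1)$. Therefore
\[
\big[\n{\nabla\p_3Y}\big]_{\frac38}^2+\{E_1^{1/2}\}_{\frac78}^2\lesssim K^2+K\cX_1 .
\]
Integrating the second identity with weight $\jt^{7/4-2\delta}$ gives $\cX_1^2\lesssim K^2+K\cX_1$.
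\end{proof}

\subsection{Top-order energy estimates}

\begin{lemma}\label{high}
We have $\cX_2\lesssim K$.
\end{lemma}

\begin{proof}
We collect the quantities that are already controlled in
\begin{align*}
R&=\n{\nabla u}+\n{\p_3V}+\jt^{\frac12}\n{\nabla\p_3u}+\jt^{-\frac12}\big(\n V+\n{\p_3Y}_{H^1}\big)\\
&\quad+\n f_{H^1}+\n{\p_tN}_{H^2}+\jt^{-1}\n N_{H^2}+\n{m^2\p_3^2N}.
\end{align*}
By Lemma \ref{low}, \eqref{l1} and \eqref{n2}, $\{R\}_{7/8}\lesssim K$. Put
\[
R_1=R+\n{\nabla^2u}+\n\Phi,\qquad K_1=(K^2+K\cX_2)^{\frac12}.
\]
Since $\n\Phi\lesssim\n{\nabla q}+\n{\p_3Z}$, interpolation gives
\begin{equation}\label{mid}
\big[\n{\nabla u}+\n\Phi\big]_{\frac38}+\big\{\n{\nabla^2u}\big\}_{\frac78}\lesssim K_1 .
\end{equation}

\textbf{Step 1. The force and the pressure.}
From $\p_tq=-c^2(\dv(\La u)+\p_tN)$ we get $\n{\p_t\Phi}\lesssim\n{\nabla^2u}+R$ and, after integrating by parts, $|\ip{u,\p_t\Phi}|\lesssim R^2$. The equation $\p_tu=\br^{-1}(Lu+f-\Phi)$ then gives, for some $c_1>0$,
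\begin{align*}
\tfrac d{dt}\ip{u,\Phi}+c_1\n\Phi^2&\lesssim\n{\nabla^2u}^2+R^2,\\
\tfrac d{dt}\ip{\nabla u,\nabla\Phi}+c_1\n{\nabla\Phi}^2&\lesssim\n{\nabla^3u}^2+R_1^2 .
\end{align*}
Integrate both with weight $\jt^{3/4-2\delta}$, using \eqref{mid} and $\ip{\nabla u,\nabla\Phi}=-\ip{\Delta u,\Phi}$. We obtain
\begin{equation}\label{R1}
\{R_1\}_{\frac78}\lesssim K_1,\qquad
\big\{\n{\nabla\Phi}\big\}_{\frac78}^2\lesssim\big\{\n{\nabla^3u}\big\}_{\frac78}^2+K_1(K_1+\cX_2).
\end{equation}
Clearly $\n{\nabla q}+\n{\p_tu}\lesssim R_1$. Take the divergence of $\Phi$ and use the last equation in \eqref{sys}. The second derivatives of $q$ combine into the Laplacian:
\[
\Delta q=\dv\Phi+2\nabla m\cdot\p_3Z-m^2\p_3^2N .
\]
It follows that
\begin{equation}\label{DD}
\cD\lesssim\n{\nabla^3u}+\n{\nabla\Phi}+R_1 .
\end{equation}

\textbf{Step 2. Commutators.}
For $\p^\alpha=\p_i\p_j$, system \eqref{sys} gives
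\begin{gather}
\br\,\p_t\p^\alpha u-L\p^\alpha u+\La(\nabla\p^\alpha q-m^2\p_3^2\p^\alpha Y)=r_\alpha-\p^\alpha(m^2\La)\,\p_3^2Y,\label{top}\\
c^{-2}\p^\alpha q+\dv(\La\p^\alpha Y)=-n_\alpha,\notag
\end{gather}
where
\begin{align*}
r_\alpha&=\p^\alpha f-[\p^\alpha,\br]\p_tu-[\p^\alpha,\La_{33}]\p_3q\,e_3
+\p_i\big(\p_j(m^2\La)\p_3^2Y\big)+\p_j\big(\p_i(m^2\La)\p_3^2Y\big),\\
n_\alpha&=[\p^\alpha,c^{-2}]q+[\p^\alpha,\La_{33}]\p_3Y_3+\p^\alpha N .
\end{align*}
The commutators are first-order operators with smooth bounded coefficients, and $|\nabla(m^2\La)|\lesssim|m|$. Hence
\[
\n{r_\alpha}_{H^{-1}}+\n{\p_tn_\alpha}\lesssim R_1,\qquad
\n{n_\alpha-\p^\alpha N}\lesssim\jt^{\frac12}R_1,\qquad \n{\p^\alpha N}\lesssim\jt R_1 .
\]
The coefficient of the last term in \eqref{top} does not vanish on $\Sigma$. For this term we integrate by parts in $y_3$ and in $y_i$:
\[
|\ip{\p^\alpha(m^2\La)\p_3^2Y,\p^\alpha w}|\lesssim\n{\p_3Y}_{H^1}\n{\nabla\p_3w}.
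\]
The right side is $O(R^2)$ for $w=u$ and $O(\jt R^2)$ for $w=Y$.

\textbf{Step 3. The weighted estimates.}
With sums over $|\alpha|=2$, put
\begin{align*}
E_2&=\sum\big(\n{\sqrt{\br}\,\p^\alpha u}^2+\n{c^{-1}\p^\alpha q}^2+\n{m\La^{1/2}\p_3\p^\alpha Y}^2\big),\\
I_2&=\sum\big(\ip{\br\,\p^\alpha u,\p^\alpha Y}+\tfrac12D(\p^\alpha Y)\big).
\end{align*}
Pair \eqref{top} with $\p^\alpha Y$ and with $\p^\alpha u$, in the duality between $H^{-1}$ and $H^1$. Step 2 and Young's inequality give
\begin{align}
I_2'+\tfrac12E_2&\lesssim R_1\n{\nabla Y}_{H^2}+\jt R_1(R_1+\cD),\label{t1}\\
\tfrac12E_2'+\sum D(\p^\alpha u)&\lesssim R_1(R_1+\cD).\label{t2}
\end{align}
Integrate \eqref{t1} with the decreasing weight $\jt^{-1/4-2\delta}$. The cross term in $I_2$ is $O(\n{\nabla u}\n{\nabla Y}_{H^2})$. By \eqref{mid} and \eqref{R1},
\[
\big[\n{\nabla^3Y}\big]_{-\frac18}^2+\{E_2^{1/2}\}_{\frac38}^2\lesssim K_1(K_1+\cX_2).
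\]
Integrating \eqref{t2} with weight $\jt^{3/4-2\delta}$ now gives
\[
[E_2^{1/2}]_{\frac38}^2+\big\{\n{\nabla^3u}\big\}_{\frac78}^2\lesssim K_1(K_1+\cX_2).
\]
Finally, $\n{(u,V)}_{H^2}\lesssim E_2^{1/2}+\n{(u,V)}+\n{\p_3Y}_{H^1}$. Together with Lemma \ref{low}, \eqref{R1} and \eqref{DD}, this shows that $\cX_2^2\lesssim K_1(K_1+\cX_2)$. Hence $\cX_2^2\lesssim K_1^2=K^2+K\cX_2$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Lemmas \ref{low} and \ref{high} prove \eqref{goal}. That is,
\[
\cX(T)\le C\big(\eps_0+\cX(T)^{3/2}\big)
\]
as long as $\cX(T)$ is below a fixed small constant, with $C$ independent of $T$. The function $\cX$ is continuous, and $\cX(0)\lesssim\eps_0$. For small $\eps_0$, a continuity argument gives $\cX(T)\lesssim\eps_0$ throughout the interval of existence. Then $\n{\nabla Y}_{L^\infty}\le\min(\delta_*,\frac12)$, so $X(t)$ is a diffeomorphism. Moreover $\n Y_{H^3}+\n u_{H^2}$ is bounded on bounded time intervals. By Proposition \ref{local} the solution is global.

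The definition of $\cX$ and \eqref{rates} give \eqref{dec1} and \eqref{dec2} with $C_1\delta$ in place of $\delta$. This suffices, since the $\delta$ of this section can be taken arbitrarily small. Lastly,
\[
|(\rho-\br,\,B-me_3)\circ X|\lesssim|V|+|Y|,\qquad |(\nabla v)\circ X|\lesssim|\nabla u|,
\]
so \eqref{dec3} follows from \eqref{dec1} and \eqref{rates}. \qed

\section{The proof of Theorem \ref{sharp}}\label{s5}

We use the estimates of Section \ref{s4} with a parameter $\delta'\le\delta/7$. In this section constants may depend on $Y_*,u_*$ and $\psi$, but not on $\eps$. The surface $\Sigma$ is a finite union of planes or of cylinders over smooth closed curves. Hence
\begin{equation}\label{trace}
\n h_{L^2(\Sigma)}\lesssim\n h^{\frac12}\n h_{H^1}^{\frac12}\le\n h_* .
\end{equation}
Define
\[
\mathcal I(t)=\int_\Sigma(\br u-LY)\cdot(n\times\nabla\p_3^2\psi)\,dS .
\]
By \eqref{sys}, $\p_t(\br u-LY)=f-\Phi$ in $L^2_{\rm loc}([0,\infty);H^1)$. On $\Sigma$ we have $m=0$ and $\La=I$, so $\Phi=\nabla q$ there. By Stokes' theorem,
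\[
\int_\Sigma\nabla q\cdot(n\times\nabla\p_3^2\psi)\,dS=0.
\]
Thus only the nonlinear term changes $\mathcal I$. By \eqref{trace} and \eqref{n3},
\[
|\mathcal I(t)-\mathcal I(0)|\lesssim\int_0^\infty\n f_*\,ds\lesssim\eps^2 .
\]
By \eqref{generic}, $|\mathcal I(t)|\gtrsim\eps$ for all $t$ if $\eps$ is small. The contribution of $\br u$ to $\mathcal I$ is $O(\eps\jt^{-3/8+\delta'})$. So there is $t_0\ge1$, independent of $\eps$, such that
\begin{equation}\label{lower}
\eps\lesssim\Big|\int_\Sigma LY\cdot(n\times\nabla\p_3^2\psi)\,dS\Big|\qquad(t\ge t_0).
\end{equation}

Let $W=(1-\p_3^2)^{-1}\p_3^2Y$. Then $\n{mW}\le\n{\p_3Z}$ and $\n W_{H^3}\lesssim\n{\nabla Y}_{H^2}$. Interpolation and \eqref{l1} give
\[
\n W_{H^1}^3\lesssim\n W^2\n W_{H^3}\lesssim\n{mW}\n W_{H^1}\n W_{H^3},
\]
so that $\n W_{H^1}^2\lesssim\n{mW}\n W_{H^3}$. Since $\Sigma$ and $n$ are invariant in $y_3$, the integral in \eqref{lower} equals $\int_\Sigma LW\cdot(n\times\nabla(1-\p_3^2)\psi)\,dS$. By \eqref{trace} and interpolation,
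\[
\eps\lesssim\n{\nabla^2W}_{L^2(\Sigma)}\lesssim\n W_{H^1}^{\frac14}\n W_{H^3}^{\frac34}\lesssim\n{\p_3Z}^{\frac18}\n{\nabla Y}_{H^2}^{\frac78}\qquad(t\ge t_0).
\]
Inserting the upper bound $\n{\nabla Y}_{H^2}\lesssim\eps t^{1/8+\delta'}$ gives $\n{\p_3Z}\gtrsim\eps t^{-7/8-7\delta'}$. Inserting instead $\n{\p_3Z}\lesssim\eps t^{-7/8+\delta'}$ gives $\n{\nabla Y}_{H^2}\gtrsim\eps t^{1/8-\delta'/7}$. Since $\n{\p_3Z}\lesssim\n{\p_3(a,b)}$, the theorem follows. \qed

\end{document}
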